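\documentclass[letterpaper, 11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\PO}{\mathsf{PO}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Ga}{\Gamma}
\newcommand{\sh}{\vartheta}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{Extremal entropy for Anosov representations}
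\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 37D40, 57K20}

\begin{abstract}
We compute the exponential growth rate of the number of almost maximally stretched closed geodesics for any two convex cocompact actions of a group on real hyperbolic spaces, in all dimensions. The rate is zero unless the maximal stretching constant is $1$. In that case it is the largest critical exponent of a subgroup on which the two length functions agree. Canary and Kim had proved vanishing when the first space is the hyperbolic plane and the constant exceeds $1$. More generally, we determine the growth indicator of every Zariski dense Borel Anosov subgroup on the boundary of its limit cone: all growth along a face comes from subgroups whose Jordan projections lie in that face. In particular, the growth indicator vanishes on the whole boundary in $\mathsf{SL}(3,\mathbb R)$ and for generic Hitchin representations. The main tool is a rigidity theorem for ergodic measures of positive entropy.
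\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a non-elementary, torsion-free, Gromov hyperbolic group, and let $\rho:G\to\PO(d,1)$ and $\sigma:G\to\PO(d',1)$ be convex cocompact representations, with $d,d'\ge2$. Each element $[g]$ of the set $[G]$ of non-trivial conjugacy classes gives a closed geodesic in each quotient manifold, of lengths $\ell_\rho(g)$ and $\ell_\sigma(g)$. The \emph{maximal stretching constant} is
$$
L=L_{\rho\sigma}:=\sup_{[g]\in[G]}\frac{\ell_\sigma(g)}{\ell_\rho(g)}.
$$
For two points in the Teichm\"uller space of a closed surface, $\log L$ is Thurston's asymmetric distance \cite{Thurston}. Canary and Kim \cite{CK} introduced the \emph{extremal entropy}
$$
\Ec_{\rho\sigma}(L):=\lim_{\epsilon\to0}\limsup_{T\to+\infty}\frac1T\log\#\left\{[g]\in[G]:\frac{\ell_\sigma(g)}{\ell_\rho(g)}\ge L-\epsilon,\ \ell_\rho(g)\le T\right\}.
$$
Their main theorem says that it vanishes for distinct points of Teichm\"uller space. More generally, they prove vanishing when $d=2$ and $L>1$ \cite[Corollary 4.1]{CK}, and they give examples with $L=1$ where it is positive. Their method leaves open the case $d\ge3$ (see \cite[Remark 4.2]{CK}) and the case $L<1$, and it gives no general formula when $L=1$.

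We compute the extremal entropy in all cases. The critical exponent of a subgroup $H\subset G$ is
$$
\delta_\rho(H):=\limsup_{T\to+\infty}\frac1T\log\#\{g\in H:\dist(o,\rho(g)o)\le T\},\qquad o\in\Hb^d.
$$

\begin{theorem}[Extremal entropy in all dimensions]\label{thm:pair}
For all $\rho$ and $\sigma$ as above,
\begin{equation}\label{eqn:pair}
\Ec_{\rho\sigma}(L)=\max\{\delta_\rho(H):H\subset G\text{ a subgroup with }\ell_\sigma=L\,\ell_\rho\text{ on }H\}.
\end{equation}
If $L\ne1$, then $\Ec_{\rho\sigma}(L)=0$.
\end{theorem}

Minimally stretched geodesics are covered by exchanging $\rho$ and $\sigma$. We in fact prove Equation \eqref{eqn:pair} for any two projective Anosov representations.

\subsection{Comments on the proof}
The proof in \cite{CK} confines extremal measures to the maximally stretched lamination of Gu\'eritaud--Kassel \cite{GK}, and then uses that a geodesic lamination on a surface has zero entropy. Our argument uses neither laminations nor Lipschitz maps. We code the geodesics of $G$ by a subshift of finite type and study an extremal ergodic measure of positive entropy. The past of a stationary process carries only $o(n)$ information about the next $n$ symbols, and we exploit this twice.

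First, in a linear Anosov representation, consider the span of the forward endpoints compatible with a given past. We show that it equals the span of the backward endpoints compatible with a given future, and that its distribution is atomic (Theorem \ref{thm:rigidity}). This step does not need extremality. The stabilizer of an atom is a subgroup $H$ which accounts for all of the entropy.

Second, extremality forces the backward endpoint to satisfy an analytic equation whose coefficients are determined by two independent futures. These futures know very little about the past, so the equation must be trivial along $H$. This says that the length functions are proportional on $H$ (Theorem \ref{thm:extremal}).

\subsection{The growth indicator on the boundary of the limit cone}
Theorem \ref{thm:pair} is an instance of a statement in arbitrary rank. Let $\mathsf G$ be a connected semisimple real algebraic group, with Cartan and Jordan projections $\kappa,\lambda:\mathsf G\to\mathfrak a^+$, and let $\Ga\subset\mathsf G$ be a Zariski dense Borel Anosov subgroup. Its \emph{limit cone} $\Bc_\Ga$ is the closure of $\Rb_{\ge0}\cdot\lambda(\Ga)$. Benoist \cite{Benoist} proved that, for any Zariski dense subgroup, this cone is convex and has non-empty interior. The \emph{growth indicator} of a subgroup $H\subset\Ga$ is defined by $\psi_H(0):=0$ and
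\begin{equation}\label{eqn:GI}
\psi_H(u):=\norm u\inf_{\Cc\ni u}\limsup_{T\to+\infty}\frac1T\log\#\{g\in H:\kappa(g)\in\Cc,\ T-1\le\norm{\kappa(g)}\le T\},
\end{equation}
where $\Cc$ ranges over open cones. It is positively homogeneous and independent of the norm. Quint \cite{Quint} proved that $\psi_\Ga$ is concave, non-negative on $\Bc_\Ga$, positive in its interior, and equal to $-\infty$ outside it.

Call a non-zero linear form $\varphi$ \emph{supporting} if $\varphi\ge0$ on $\Bc_\Ga$. Every boundary point of $\Bc_\Ga$ lies in a \emph{face} $F_\varphi:=\Bc_\Ga\cap\ker\varphi$ with $\varphi$ supporting. A subgroup $H\subset\Ga$ is \emph{$\varphi$-null} if $\varphi(\lambda(g))=0$ for all $g\in H$. By Benoist's theorem, such a subgroup is never Zariski dense.

\begin{theorem}[Boundary values of the growth indicator]\label{thm:GI}
Let $\Ga\subset\mathsf G$ be a Zariski dense Borel Anosov subgroup and let $\varphi$ be a supporting form. For every $u\in F_\varphi$,
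$$
\psi_\Ga(u)=\max\ \sum_{j=1}^m\psi_{H_j}\big(u^{(j)}\big),
$$
where the maximum is over $m\ge0$, non-elementary $\varphi$-null subgroups $H_1,\dots,H_m$, and vectors $u^{(j)}\in F_\varphi$ with $u-\sum_j u^{(j)}\in F_\varphi$. Moreover, $\psi_\Ga$ vanishes identically on $F_\varphi$ if and only if every $\varphi$-null subgroup is elementary.
\end{theorem}

\subsection{Vanishing and non-vanishing}
Theorem \ref{thm:GI} turns the question of vanishing into an algebraic one.

\begin{corollary}[Vanishing on the boundary]\label{cor:vanishing}
Let $\Ga\subset\mathsf G$ be a Zariski dense Borel Anosov subgroup.
\begin{enumerate}
\item If $\mathsf G$ is $\SL(3,\Rb)$ or $\SL(3,\mathbb C)$, then $\psi_\Ga=0$ on $\partial\Bc_\Ga$.
\item If all non-elementary subgroups of $\Ga$ are Zariski dense, then $\psi_\Ga=0$ on $\partial\Bc_\Ga$.
\item Suppose $\mathsf G=\prod_{i=1}^r\mathsf{SO}_0(d_i,1)$ with $d_i\ge2$, and use the translation lengths as coordinates on $\mathfrak a$. Then $\psi_\Ga=0$ on every face whose non-zero vectors all have pairwise distinct coordinates.
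\end{enumerate}
\end{corollary}

By Long--Reid--Wolff \cite{LRW}, the hypothesis of Item (2) holds for all Hitchin representations of a closed surface group into $\SL(n,\Rb)$, $n\ge3$, outside a countable union of proper subvarieties.

Canary and Kim proved that $\psi_\Ga=0$ on $\partial\Bc_\Ga$ for a product of two distinct Fuchsian representations of a closed surface group \cite[Corollary 1.2]{CK}. This already fails with three factors.

\begin{proposition}[Three Fuchsian factors]\label{prop:three}
Let $c$ be a non-separating simple closed curve on a closed orientable hyperbolic surface $S$ with holonomy $\rho_0$, and let $\rho_t$ be the twist deformation along $c$. Then $\Ga:=(\rho_{-1}\times\rho_0\times\rho_1)(\pi_1(S))$ is Zariski dense in $\mathsf{SO}_0(2,1)^3$, the vector $(1,1,1)$ lies in $\partial\Bc_\Ga$, and
$$
\psi_\Ga(1,1,1)=\delta_{\rho_0}(\pi_1(S-c))>0.
$$
\end{proposition}

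\begin{remark}
The subgroups we construct are stabilizers of linear subspaces. We do not know whether they can always be chosen finitely generated.
\end{remark}

\subsection{Historical remarks}
Growth in interior directions of the limit cone is well understood, see Quint \cite{Quint}, Sambarino \cite{Sambarino} and the references in \cite{CK}. For boundary directions, the closest earlier work is \cite{CK}. The shape of the boundary for products of Fuchsian representations was studied by Danciger--Gu\'eritaud--Kassel \cite{DGK} and Nolte \cite{Nolte}. Dai--Knieper \cite{DK} studied maximally stretched measures in variable negative curvature.

In ergodic optimization, the maximizing measures of a generic H\"older potential have zero entropy by Morris \cite{Morris}. Closer to our setting, Bochi--Rams \cite{BR}, building on Bousch--Mairesse \cite{BM}, proved zero entropy for the Lyapunov-optimizing measures of dominated one-step $2\times2$ cocycles satisfying a non-overlapping condition. Like them, we use a sub-action to constrain the endpoints of optimal orbits. Their conclusion then comes from the geometry of the projective line, which is not available here.

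Several ideas in Section \ref{sec:rigidity} have antecedents. The sublinearity of the information shared by past and future is a symbolic counterpart of the asymptotic product structure of Barreira--Pesin--Schmeling \cite{BPSch}. Comparing forward and backward conditional measures to obtain rigidity is the theme of Einsiedler--Lindenstrauss \cite{EL} in higher rank. Selecting a good scale by pigeonholing entropy is familiar from work of Hochman \cite{Hochman}. Playing transverse expansion against the accumulation of a non-atomic measure near the diagonal appears in Benoist--Quint \cite{BQ} and Ioana--Shalom \cite{IS}. We use none of these results directly.

\section{Anosov representations and symbolic dynamics}\label{sec:prelim}

From now on $G$ is a non-elementary Gromov hyperbolic group, possibly with torsion, and $|g|$ is the word length for a fixed finite symmetric generating set. The letters $C$ and $c$ denote positive constants.

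\subsection{Projective Anosov representations}
Let $V$ be a Euclidean space, and give $\Pb(V)$ the metric $\dist([v],[w]):=|v\wedge w|/(|v||w|)$. A representation $\tau:G\to\SL^\pm(V)$ is \emph{projective Anosov} if the two largest singular values of $\tau(g)$ satisfy $s_2/s_1\le Ce^{-c|g|}$ for all $g$. We set
$$
\kappa_\tau(g):=\log\norm{\tau(g)}\quad\text{and}\quad\ell_\tau(g):=\lim_{n\to+\infty}\kappa_\tau(g^n)/n.
$$
Then $c|g|-C\le\kappa_\tau(g)\le C|g|$. A convex cocompact representation into $\PO(d,1)$, viewed as acting on $\Rb^{d,1}$ and preserving the future cone, is projective Anosov. In that case $\kappa_\tau$ is the displacement of a basepoint and $\ell_\tau$ is the translation length.

We use the following standard facts, see \cite[Sections 2--4 and Appendix A]{BPS}.
\begin{enumerate}
\item[(A1)] There are continuous equivariant injections $\xi:\partial G\to\Pb(V)$ and $\xi^*:\partial G\to\Pb(V^*)$ such that $\xi^*(a)$ annihilates $\xi(b)$ if and only if $a=b$. If $g$ has infinite order and attracting fixed point $g^+$, then $\xi(g^+)$ is an eigenline of $\tau(g)$ whose eigenvalue has modulus $e^{\ell_\tau(g)}$.
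\item[(A2)] If $|gg'|\ge|g|+|g'|-D$, then $|\kappa_\tau(gg')-\kappa_\tau(g)-\kappa_\tau(g')|$ is bounded in terms of $D$.
\item[(A3)] If $g$ lies on a geodesic ray from $1$ to $a\in\partial G$ and $w\in\xi(g^{-1}a)$, then $|\tau(g)w|\ge c\norm{\tau(g)}|w|$.
\end{enumerate}
Since $|\tau(g)w\wedge\tau(g)w'|\le s_1s_2|w\wedge w'|$, Item (A3) implies:
\begin{enumerate}
\item[(A4)] There is $\eta_0\in(0,1)$ such that, for $g$ and $a$ as in (A3), $\tau(g)$ is $Ce^{-c|g|}$-Lipschitz on the closed $\eta_0$-ball about $\xi(g^{-1}a)$. If $g$ also lies on a geodesic ray from $1$ to $a'$, then $\dist(\xi(a),\xi(a'))\le Ce^{-c|g|}$.
\end{enumerate}
The dual representation $\tau^*$ is projective Anosov with limit map $\xi^*$. A tensor product of projective Anosov representations is projective Anosov, and its limit map is the tensor product of the limit maps.

\subsection{Length vectors}\label{subsec:vectors}
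Fix projective Anosov representations $\rho_i:G\to\SL^\pm(V_i)$, $1\le i\le r$, with limit maps $\xi_i$ and $\xi_i^*$. Put
$$
\kappa(g):=(\kappa_{\rho_i}(g))_i\in\Rb^r\quad\text{and}\quad\lambda(g):=(\ell_{\rho_i}(g))_i\in\Rb^r.
$$
Let $\Bc$ be the closed convex cone generated by $\lambda(G)$. Growth indicators of subgroups, supporting forms, faces and null subgroups are defined as in the introduction.

This includes the setting of Theorem \ref{thm:GI}. Indeed, for each simple restricted root $\alpha$ of $\mathsf G$ there is a linear representation of $\mathsf G$ in which $\log s_1=\chi_\alpha\circ\kappa$ and $\log(s_1/s_2)=\alpha\circ\kappa$, and the weights $\chi_\alpha$ form a basis of $\mathfrak a^*$ (see \cite[Section 8]{BPS}). One takes $G=\Ga$ and restricts these representations to it.

\begin{lemma}\label{lem:jordan}
\leavevmode
\begin{enumerate}
\item Every conjugacy class contains an element $g$ with $\norm{\kappa(g)-\lambda(g)}\le C$.
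\item For each non-elementary subgroup $H$ there are a constant $C$ and a map $g\mapsto\widetilde g$ from $H$ to $H$ such that $\norm{\kappa(g)-\lambda(\widetilde g)}\le C$, and at most $C(1+T)$ elements with $|g|\le T$ are sent into any one conjugacy class of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $g$ \emph{$D$-straight} if $|g^{n+1}|\ge|g^n|+|g|-D$ for all $n\ge1$. By (A2), $\kappa-\lambda$ is bounded on $D$-straight elements. For large $D$, the following are standard consequences of the stability of local quasi-geodesics (see \cite{GH}). A shortest element in any conjugacy class is $D$-straight. There is a finite set $E\subset H$ such that $gE$ contains a $D$-straight element $\widetilde g$ for every $g\in H$. Finally, a long $D$-straight element has an axis passing uniformly close to $1$, so a conjugacy class contains $O(1+T)$ many $D$-straight elements of length at most $T$. Both items follow.
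\end{proof}

\subsection{Coding}
By Cannon's theorem (see \cite[Chapter 9]{GH}), there is a finite directed graph with edges labelled by generators, and a vertex from which all others can be reached, with the following property. The paths starting at that vertex spell geodesic words, and they represent each element of $G$ exactly once. It follows that every path spells a geodesic word, and that the number of paths representing a given element is at most the number of vertices.

Let $\Sigma$ be the space of bi-infinite edge paths $x=(x_j)_{j\in\mathbb Z}$, with the shift $\sh$. The \emph{past} of $x$ is $(x_j)_{j<0}$ and its \emph{future} is $(x_j)_{j\ge0}$. Define $g_0(x):=1$ and $g_{n+1}(x):=g_n(x)\cdot\operatorname{label}(x_n)$ for all $n\in\mathbb Z$. This is a geodesic in $G$. Its endpoints $x^-\ne x^+$ are continuous functions of the past and of the future, respectively, and
$$
(\sh^nx)^\pm=g_n(x)^{-1}x^\pm.
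$$
By (A4), the symbols $x_0,\dots,x_{n-1}$ determine $\xi(x^+)$ up to $Ce^{-cn}$, and $x_{-n},\dots,x_{-1}$ determine $\xi(x^-)$ up to $Ce^{-cn}$.

Define $\Phi:\Sigma\to\Rb^r$ by $\Phi_i(x):=\log|\rho_i(g_1(x))w|$, where $w\in\xi_i((\sh x)^+)$ is a unit vector. This is a H\"older function of the future. By (A3), its Birkhoff sums satisfy
\begin{equation}\label{eqn:birkhoff}
S_n\Phi(x)=\kappa(g_n(x))+O(1).
\end{equation}
In particular, $S_n\Phi(x)=\lambda(g_n(x))$ if $\sh^nx=x$. For an invariant probability measure $\mu$, write $h(\mu)$ for its entropy and $\lambda(\mu):=\int\Phi\,d\mu\ne0$.

An ergodic measure $\mu$ is carried by the set $\Sigma_\mu$ of paths in one strongly connected component of the graph. Any finite path in that component can be closed up by adding boundedly many edges. Hence
\begin{equation}\label{eqn:closing}
S_n\Phi(x)\text{ is within bounded distance of }\lambda(G)\quad\text{for }x\in\Sigma_\mu,\ n\ge0,
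\end{equation}
and so $\lambda(\mu)\in\Bc$.

\subsection{Entropy and growth}

\begin{lemma}\label{lem:variational}
\leavevmode
\begin{enumerate}
\item If $\psi_G(u)>0$, then there are $s>0$ and an invariant probability measure $\mu$ with $u=s\lambda(\mu)$ and $\psi_G(u)\le s\,h(\mu)$.
\item Let $\mu$ be ergodic and let $H\subset G$ be a subgroup. Suppose that $\mu(A)>0$ and that $g_n(x)\in H$ whenever $x,\sh^nx\in A$. Then $\psi_H(\lambda(\mu))\ge h(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are $T_j\to+\infty$ and sets of at least $e^{(\psi_G(u)-o(1))T_j}$ elements on which $\kappa/T_j\to u$ uniformly. After deleting a bounded number of edges at each end, any long path extends to a bi-infinite one. We may pigeonhole the length $n_j$ of the remaining path, and pass to a subsequence with $n_j/T_j\to s\in(0,+\infty)$. This gives sets $E_j\subset\Sigma$ of at least $e^{(\psi_G(u)-o(1))T_j}$ points, with distinct words $x_0\cdots x_{n_j-1}$, on which $S_{n_j}\Phi/T_j\to u$ uniformly. Let $\mu$ be a weak-$*$ limit point of the measures
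$$
\frac1{n_j\,\#E_j}\sum_{x\in E_j}\sum_{k<n_j}\delta_{\sh^kx}.
$$
Then $s\lambda(\mu)=u$. Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Walters} gives $h(\mu)\ge\liminf_j n_j^{-1}\log\#E_j\ge\psi_G(u)/s$.

(2) By ergodicity, $\mu(A\cap\sh^{-n}A)\ge\mu(A)^2/2$ for infinitely many $n$. Fix $\epsilon>0$. For large such $n$, the Shannon--McMillan--Breiman theorem, the ergodic theorem and Equation \eqref{eqn:birkhoff} give at least $e^{(h(\mu)-\epsilon)n}$ distinct elements $g_n(x)\in H$ with $\norm{\kappa(g_n(x))-n\lambda(\mu)}\le\epsilon n$. Now let $\epsilon\to0$.
\end{proof}

\section{Rigidity of measures of positive entropy}\label{sec:rigidity}

In this section $\mu$ is an ergodic measure on $\Sigma$ with $h:=h(\mu)>0$, and $\tau:G\to\SL^\pm(V)$ is any projective Anosov representation, with limit map $\xi$. We write $gW$ for $\tau(g)W$, and $v(a)$ for a measurably chosen unit vector in $\xi(a)$.

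Let $\mu_x^+$ be the conditional law of $x^+$ given the past, and let $\mu_x^-$ be the conditional law of $x^-$ given the future. Let $W^\pm(x)\subset V$ be the smallest subspace containing $\xi(a)$ for $\mu_x^\pm$-almost every $a$. Thus $W^+$ is a measurable function of the past and $W^-$ is a measurable function of the future.

\begin{theorem}\label{thm:rigidity}
There is a subspace $U\subset V$ such that, for $\mu$-almost every $x$,
$$
W^+(x)=W^-(x)\in\{gU:g\in G\}.
$$
\end{theorem}

We write $\Ent$ for Shannon entropy and $I$ for mutual information. Recall that
\begin{equation}\label{eqn:entropy}
\Ent(x_0,\dots,x_{n-1}\mid\text{past})=nh\quad\text{and}\quad\Ent(x_0,\dots,x_{n-1})=nh+o(n).
\end{equation}
All the properties of $\Sigma$ and $\mu$ used in this section are preserved by reversing time. So each statement has a mirror version, with the past and the future exchanged.

For non-zero subspaces, set $\dist(W,W'):=\max\{\dist(v,W'):v\in W,\ |v|=1\}$. This satisfies the triangle inequality and vanishes exactly when $W\subset W'$. On each Grassmannian it is the operator norm distance between orthogonal projections, and $G$ acts by bi-Lipschitz maps. One can choose a linear form $Q$, measurably in $(W,W')$, with
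\begin{equation}\label{eqn:form}
\norm Q\le1,\qquad Q|_{W'}=0,\qquad\norm{Q|_W}=\dist(W,W').
\end{equation}

\subsection{Conditional spans}

\begin{lemma}\label{lem:spans}
The following hold for $\mu$-almost every $x$.
\begin{enumerate}
\item $W^\pm(x)=g_n(x)W^\pm(\sh^nx)$ for all $n\in\mathbb Z$, and $\dim W^\pm(x)$ is a constant which is at least $2$.
\item $\mu_x^\pm\{a:\xi(a)\subset W'\}=0$ for every proper subspace $W'$ of $W^\pm(x)$. In particular, $\mu_x^\pm$ has no atoms.
\item Both $\xi(x^+)$ and $\xi(x^-)$ lie in $W^\pm(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $W^+$. For $n\ge0$, the conditional law of $x^+$ given $(x_j)_{j<n}$ is $g_n(x)_*\mu^+_{\sh^nx}$.

(1) For $n=1$, this law is obtained from $\mu_x^+$ by conditioning on the finite-valued variable $x_0$. So it is absolutely continuous with respect to $\mu_x^+$, and $g_1(x)W^+(\sh x)\subset W^+(x)$. By invariance and ergodicity of $\mu$, the dimension is constant and the inclusion is an equality.

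If the dimension were $1$, then $x^+$ would be a function of the past. Geodesic rays from $1$ to the same point stay uniformly close. So, given the past, $g_n(x)$ would take a bounded number of values, and so would the path $x_0\cdots x_{n-1}$. This contradicts Equation \eqref{eqn:entropy}, since $h>0$.

(2) Let $p(x)$ be the supremum of the masses in question. It is attained, by upper semicontinuity on the compact set of hyperplanes of $W^+(x)$, so $p(x)<1$. By Poincar\'e recurrence, $\liminf_np(\sh^nx)<1$ almost surely. Fix a typical past, and suppose that a proper subspace $W'$ has positive mass. By the martingale theorem, for almost every continuation $x$ of this past with $\xi(x^+)\subset W'$,
$$
p(\sh^nx)\ge\mu^+_{\sh^nx}\{a:\xi(a)\subset g_n(x)^{-1}W'\}\longrightarrow1.
$$
This is a contradiction.

(3) The claim for $x^+$ is clear. The compact set $\Lambda(x):=\{a\in\partial G:\xi(a)\subset W^+(x)\}$ has positive diameter in a visual metric, and $\Lambda(\sh^{-n}x)=g_{-n}(x)^{-1}\Lambda(x)$. If $x^-\notin\Lambda(x)$, then the diameters of these sets tend to $0$, because $g_{-n}(x)\to x^-$. By Poincar\'e recurrence, this has probability zero.
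\end{proof}

For $\epsilon>0$, define
$$
\omega(\epsilon):=\max_\pm\int\sup_{Q\in V^*}\mu_x^\pm\left\{a:|Q(v(a))|<\epsilon\norm{Q|_{W^\pm(x)}}\right\}d\mu(x).
$$
By Lemma \ref{lem:spans}(2) and compactness of the unit sphere of $W^\pm(x)^*$, the integrand tends to $0$ with $\epsilon$ for almost every $x$. Hence
\begin{equation}\label{eqn:omega}
\lim_{\epsilon\to0}\omega(\epsilon)=0.
\end{equation}

\subsection{Resampling the future}
Fix integers $m,M\ge1$. Let $x,y^1,\dots,y^m$ be random paths, each of law $\mu$, which have the same past and are conditionally independent given that past. Put
$$
Y_n:=\left(y^i_j:1\le i\le m,\ 0\le j<Mn\right).
$$
By Equation \eqref{eqn:entropy},
\begin{equation}\label{eqn:information}
I(x;Y_n)=\Ent(Y_n)-\Ent(Y_n\mid x)\le m\Ent(x_0,\dots,x_{Mn-1})-mMnh=o(n).
\end{equation}
The next lemma says that $Y_n$ is of no help in finding a linear equation for the backward endpoint.

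\begin{lemma}\label{lem:key}
There are integers $t_n\in[n,2n]$ with the following property. Let $z_n:=\sh^{-t_n}x$, and let $\Dc_n$ be the $\sigma$-algebra generated by $Y_n$ and $(x_j)_{j\ge-t_n}$. For any $\Dc_n$-measurable random linear forms $Q_n\in V^*$ and any $\epsilon>0$,
$$
\limsup_{n\to+\infty}\Pr\left(|Q_n(v(z_n^-))|<\epsilon\norm{Q_n|_{W^-(z_n)}}\right)\le\omega(2\epsilon).
$$
\end{lemma}

\begin{proof}
Choose integers $k=k_n\to+\infty$ with $k\le n$ and $kI(x;Y_n)/n\to0$. Let $t$ range over the numbers $n+lk$ with $0\le l<\lfloor n/k\rfloor$. By the chain rule,
$$
\sum_tI\big(x_{-t-k},\dots,x_{-t-1};Y_n\mid(x_j)_{j\ge-t}\big)\le I(x;Y_n).
$$
So we can choose $t_n$ for which the corresponding term tends to $0$. Note that $z_n$ has law $\mu$, and that its future is $(x_j)_{j\ge-t_n}$.

Consider the last $k$ symbols of the past of $z_n$. By Pinsker's inequality, the expected total variation distance between their conditional law given $\Dc_n$ and their conditional law given the future of $z_n$ tends to $0$. We can therefore couple $z_n$ with a path $\bar z_n$ having the same future, so that the conditional law of $\bar z_n^-$ given $\Dc_n$ is $\mu^-_{z_n}$, and the two paths share these $k$ symbols with probability tending to $1$. When they do, $v(z_n^-)$ and $v(\bar z_n^-)$ are $Ce^{-ck}$-close up to sign. Both vectors lie in $W^-(z_n)$. Thus, for large $n$, the event in the statement implies
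$$
|Q_n(v(\bar z_n^-))|<2\epsilon\norm{Q_n|_{W^-(z_n)}}
$$
outside a set of probability $o(1)$. This last event has probability at most $\omega(2\epsilon)$.
\end{proof}

\begin{lemma}\label{lem:zero dim}
We have $W^+=W^-$ almost everywhere. If $\nu$ is the law of $W:=W^\pm$ on the Grassmannian, then
$$
\frac1n\log\nu\big(B(w,e^{-n})\big)\longrightarrow0\quad\text{in }\nu\text{-probability}.
$$
\end{lemma}

\begin{proof}
Take $m:=\dim W^+$. By Lemma \ref{lem:spans}(2), the lines $\xi((y^i)^+)$ almost surely span $W^+(x)$, and $Y_n$ determines them up to $Ce^{-cMn}$. Hence, given $D\ge2$, if $M$ is large there are $m$-dimensional subspaces $\widehat W_n$, depending only on $Y_n$, such that
\begin{equation}\label{eqn:estimator}
\Pr\big(\dist(\widehat W_n,W^+(x))\le e^{-Dn}\big)\longrightarrow1.
\end{equation}
Choose $D$ so that all elements with $|g|\le2n$ are $e^{(D-1)n}$-Lipschitz on the Grassmannian.

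Let $t_n$ and $z_n$ be as in Lemma \ref{lem:key}, and set $W_n':=g_{-t_n}(x)^{-1}\widehat W_n$. Then $\dist(W_n',W^+(z_n))\to0$ in probability. Both $W^-(z_n)$ and $W_n'$ are $\Dc_n$-measurable. Let $Q_n$ be the form \eqref{eqn:form} for the pair $(W^-(z_n),W_n')$. By Lemma \ref{lem:spans}(3), $v(z_n^-)\in W^+(z_n)$, so $Q_n(v(z_n^-))\to0$ in probability. Lemma \ref{lem:key} and Equation \eqref{eqn:omega} then show that
$$
\dist(W^-(z_n),W_n')=\norm{Q_n|_{W^-(z_n)}}\longrightarrow0
$$
in probability. Therefore $\dist(W^-(z_n),W^+(z_n))\to0$ in probability. The law of this variable does not depend on $n$, so $W^-\subset W^+$ almost everywhere. The mirror argument gives the reverse inclusion.

Now fix $\epsilon>0$, and let $E_n$ be the set of values of $(x,Y_n)$ for which
$$
\dist(\widehat W_n,W(x))\le e^{-n}/2\quad\text{and}\quad\nu\big(B(W(x),e^{-n})\big)\le e^{-\epsilon n}.
$$
For a fixed value of $Y_n$, all the corresponding subspaces $W(x)$ lie in the closed $e^{-n}$-ball about any one of them. So $E_n$ has measure at most $e^{-\epsilon n}$ for the product of the laws of $x$ and $Y_n$. The data processing inequality gives
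$$
\Pr(E_n)\le\frac{I(x;Y_n)+\log2}{\epsilon n},
$$
which tends to $0$ by Equation \eqref{eqn:information}. Together with Equation \eqref{eqn:estimator}, this proves the second claim.
\end{proof}

\subsection{Existence of an atom}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
It suffices to find an atom $U$ of $\nu$, since the set $\{x:W(x)\in G\cdot U\}$ is then invariant and has positive measure. Suppose that $\nu$ has no atoms. We write $\nu^B$ for the normalized restriction of $\nu$ to a set $B$, and likewise for other measures.

\smallskip\noindent
\emph{Step 1: expansion in both time directions.} Let $0<\eta\le\eta_0$. Choose $x$ with law $\mu$, and then $w$ with law $\nu^{B(W(x),\eta)}$. We claim that there is $k\ge1$, independent of $\eta$, such that for both signs
\begin{equation}\label{eqn:expansion}
\Pr\Big(\dist\big(g_{\pm k}(x)^{-1}w,W(\sh^{\pm k}x)\big)>\dist(w,W(x))\Big)>\frac23.
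\end{equation}
Put $s:=\dist(w,W(x))$. It is almost surely positive, because $\nu$ has no atoms. If the inequality inside \eqref{eqn:expansion} fails for the plus sign, then $g_k(x)^{-1}w$ contains a line within distance $s$ of $\xi((\sh^kx)^+)$. By (A4), $w$ then contains a line within distance $Ce^{-ck}s$ of $\xi(x^+)$. So the form $Q$ given by \eqref{eqn:form} for the pair $(W(x),w)$ satisfies
$$
|Q(v(x^+))|\le Ce^{-ck}\norm{Q|_{W(x)}}.
$$
Since $W=W^+$ is a function of the past, the conditional law of $x^+$ given the past and $w$ is $\mu_x^+$. Hence the last inequality has probability at most $\omega(2Ce^{-ck})$, which is less than $1/3$ for large $k$. The minus sign is handled in the same way, because $W=W^-$ is also a function of the future. Fix such a $k$.

\smallskip\noindent
\emph{Step 2: choice of scales.} Let $R>1$ be a bi-Lipschitz constant on the Grassmannian for all elements with $|g|\le k$. The functions $b_j(w):=-\log\nu(B(w,R^{-2j}))$ are non-negative and non-decreasing in $j$, so
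$$
\frac1n\sum_{j<n}\int\min\{1,b_{j+1}-b_j\}\,d\nu\le\int\min\{1,b_n/n\}\,d\nu.
$$
The right side tends to $0$ by Lemma \ref{lem:zero dim}. Hence there is a sequence of radii $\eta=R^{-2j-1}\to0$ along which
\begin{equation}\label{eqn:flat}
\frac{\nu(B(w,\eta/R))}{\nu(B(w,R\eta))}\longrightarrow1\quad\text{in }\nu\text{-probability}.
\end{equation}

\smallskip\noindent
\emph{Step 3: almost equivariance.} Write $\approx$ if the total variation distance between two measures depending on $x$ tends to $0$ in probability along this sequence. We claim that
\begin{equation}\label{eqn:equivariance}
\big(g_k(x)^{-1}\big)_*\nu^{B(W(x),\eta)}\approx\nu^{B(W(\sh^kx),\eta)}.
\end{equation}
It is enough to work on each of the finitely many events $\{g_k(x)=g\}$. Let $\nu_1$ and $\nu_2$ be the images of the restriction of $\mu$ to this event under $W$ and $W\circ\sh^k$. Then $\nu_1,\nu_2\le\nu$ and $\nu_2=(g^{-1})_*\nu_1$. Put $w_1:=W(x)$ and $w_2:=W(\sh^kx)=g^{-1}w_1$.

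The Besicovitch differentiation theorem holds for balls in any finite-dimensional normed space \cite[Sections 2.8--2.9]{Federer}. So $w_i$ is almost surely a Lebesgue point of $d\nu_i/d\nu$ at which this density is positive. Therefore
$$
\nu^{B(w_1,\eta)}\approx\nu_1^{B(w_1,\eta)}\quad\text{and}\quad\nu^{B(w_2,R\eta)}\approx\nu_2^{B(w_2,R\eta)}.
$$
The sets $g^{-1}B(w_1,\eta)$ and $B(w_2,\eta)$ both lie between $B(w_2,\eta/R)$ and $B(w_2,R\eta)$. By Equation \eqref{eqn:flat}, they carry asymptotically all the mass of $\nu^{B(w_2,R\eta)}$, and hence of $\nu_2^{B(w_2,R\eta)}$. So
$$
(g^{-1})_*\nu^{B(w_1,\eta)}\approx\nu_2^{g^{-1}B(w_1,\eta)}\approx\nu_2^{B(w_2,R\eta)}\approx\nu^{B(w_2,R\eta)}\approx\nu^{B(w_2,\eta)},
$$
which proves the claim.

\smallskip\noindent
\emph{Step 4: contradiction.} Let $E$ be the set of pairs $(x,w)$ with
$$
\dist\big(g_k(x)^{-1}w,W(\sh^kx)\big)>\dist(w,W(x)).
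$$
If $w$ is chosen with law $\nu^{B(W(x),\eta)}$, then $E$ has probability more than $2/3$, by \eqref{eqn:expansion}. Suppose instead that $w=g_k(x)w'$, where $w'$ is chosen with law $\nu^{B(W(\sh^kx),\eta)}$. We have $g_{-k}(\sh^kx)^{-1}=g_k(x)$. So the minus case of \eqref{eqn:expansion}, applied to $(\sh^kx,w')$, shows that $E$ now has probability less than $1/3$. By \eqref{eqn:equivariance}, the total variation distance between these two laws of $(x,w)$ tends to $0$. This is a contradiction.
\end{proof}

\section{Extremal measures and null subgroups}

We return to the representations $\rho_1,\dots,\rho_r$ of Section \ref{subsec:vectors}, and fix a supporting form $\varphi(u)=\sum_i\varphi_iu_i$.

\begin{theorem}\label{thm:extremal}
Let $\mu$ be an ergodic measure on $\Sigma$ with $\varphi(\lambda(\mu))=0$ and $h(\mu)>0$. Then there is a non-elementary $\varphi$-null subgroup $H$ with $\psi_H(\lambda(\mu))\ge h(\mu)$.
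\end{theorem}

Fix such a measure $\mu$. Throughout this section, $x$ and $y$ are random paths of law $\mu$ which have the same past and are conditionally independent given it. For distinct $a,b\in\partial G$, choose unit vectors $f_i\in\xi_i^*(a)$ and $v_i\in\xi_i(b)$, and set
$$
\Theta(a,b):=\sum_i\varphi_i\log|f_i(v_i)|.
$$
By (A1) and compactness of $\Sigma$, there is $c_0>0$ such that $|f_i(v_i)|\ge c_0$ whenever $a$ and $b$ are the two endpoints of a path in $\Sigma$.

\subsection{A sub-action}
The next lemma is the only place where $\varphi(\lambda(\mu))=0$ is used. The function $\beta$ is the classical sub-action of ergodic optimization, see \cite{Jenkinson}.

\begin{lemma}\label{lem:subaction}
There is a H\"older function $\beta:\Sigma_\mu\to\Rb$, depending only on the future, such that almost surely
$$
\Theta(x^-,y^+)-\Theta(x^-,x^+)=\beta(y)-\beta(x).
$$
\end{lemma}

\begin{proof}
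Let $F:=\varphi\circ\Phi$. By Equation \eqref{eqn:closing}, the sums $S_nF$ are uniformly bounded below on $\Sigma_\mu$. Define
$$
\beta(x):=\inf\{S_nF(z):n\ge0,\ z\in\Sigma_\mu,\ \sh^nz\text{ has the same future as }x\}.
$$
If two futures share their first $N\ge1$ symbols, then the same paths can precede them, and the resulting sums differ by $O(e^{-cN})$. So $\beta$ is H\"older. By definition, $\beta\circ\sh\le\beta+F$. Since $\int F\,d\mu=0$, equality holds almost everywhere.

Let $f_i\in\xi_i^*(x^-)$ be unit vectors, and put $\Psi(x):=\sum_i\varphi_i\log|f_i\circ\rho_i(g_1(x))|$. This depends only on $(x_j)_{j\le0}$. Equivariance of the limit maps gives
$$
\Theta\big((\sh x)^-,(\sh x)^+\big)-\Theta(x^-,x^+)=F(x)-\Psi(x).
$$
So the continuous function $J(x):=\Theta(x^-,x^+)-\beta(x)$ satisfies $J\circ\sh-J=-\Psi$ almost everywhere. Since $x$ and $y$ have the same past, it follows that almost surely $J(x)-J(y)=J(\sh^{-n}x)-J(\sh^{-n}y)$ for all $n\ge0$. The right side tends to $0$ by uniform continuity.
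\end{proof}

\subsection{The subgroup}
For the rest of this section, fix $c>0$ so that $N$ symbols determine the values of $\xi_i$, $\xi_i^*$ and $\beta$, on the relevant side, up to $O(e^{-cN})$. Fix $C_0$ so that $\norm{\rho_i(g)}\norm{\rho_i(g)^{-1}}\le e^{C_0n}$ for all $i$ whenever $|g|\le2n$. Then choose an integer $K$ with
\begin{equation}\label{eqn:K}
cK>C_0.
\end{equation}
Apply Theorem \ref{thm:rigidity} to the representations
$$
\tau_1:=\bigotimes_i(\rho_i^*)^{\otimes K}\quad\text{and}\quad\tau_2:=\bigotimes_i\rho_i.
$$
Their conditional spans $W_1$ and $W_2$ take countably many values. So there are subspaces $U_1,U_2$ for which the set
$$
A:=\{x:W_1(x)=U_1,\ W_2(x)=U_2\}
$$
has positive measure. Up to a null set, $A$ is determined by the past. Let
$$
H:=\{g\in G:\tau_1(g)U_1=U_1\text{ and }\tau_2(g)U_2=U_2\}.
$$
By Lemma \ref{lem:spans}(1), after discarding a null set, $g_n(x)\in H$ whenever $x,\sh^nx\in A$. Lemma \ref{lem:variational}(2) now gives $\psi_H(\lambda(\mu))\ge h(\mu)>0$. In particular, $H$ is non-elementary, since elementary subgroups meet balls of $G$ in sets of at most linear size. It remains to show that $H$ is $\varphi$-null.

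Fix $\gamma\in H$ of infinite order. Let $X_i$ be the logarithm of the hyperbolic part of $\rho_i(\gamma)$. That is, $X_i$ acts by $\log|\zeta|$ on the generalized eigenspace of $\rho_i(\gamma)$ for each eigenvalue $\zeta\in\mathbb C$. For distinct $a,b\in\partial G$, with $f_i\in\xi_i^*(a)$ and $v_i\in\xi_i(b)$ non-zero, define
$$
\dot\Theta(a,b):=\sum_i\varphi_i\frac{f_i(X_iv_i)}{f_i(v_i)}.
$$
By (A1), for $a\ne\gamma^\pm$ we have
\begin{equation}\label{eqn:periods}
\dot\Theta(a,\gamma^+)=\varphi(\lambda(\gamma))\quad\text{and}\quad\dot\Theta(a,\gamma^-)=-\varphi(\lambda(\gamma^{-1})).
\end{equation}
Define an endomorphism $\mathbf X$ of $\bigotimes_i(V_i^*)^{\otimes K}$ by
$$
\mathbf X\bigotimes_ie_i^{\otimes K}=\frac d{ds}\Big|_{s=0}\bigotimes_i\big(e_i\circ\exp(sX_i)\big)^{\otimes K},
$$
that is, as the derivation induced by the maps $e_i\mapsto e_i\circ X_i$. Then $-\mathbf X$ is the logarithm of the hyperbolic part of $\tau_1(\gamma)$. So $\mathbf X$ is a polynomial in $\tau_1(\gamma)$, and it preserves $U_1$.

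\begin{lemma}\label{lem:derivative}
Almost surely on the event $\{x\in A\}$, we have $\dot\Theta(x^-,y^+)=\dot\Theta(x^-,x^+)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:key} to $\tau_1$, with $m=1$, $M=K$ and $y^1=y$. This gives $t_n$, $z_n$ and $\Dc_n$. We will build $\Dc_n$-measurable linear forms which contradict that lemma if the claim fails. Below, $n$ is large, and implicit constants may depend on $K$ and $\gamma$ but not on $n$.

Let $\widehat y\in\Sigma_\mu$ be a path which agrees with $y$ at the indices $-t_n\le j<Kn$ and depends only on those symbols. Since $y_j=x_j$ for $j<0$, it is $\Dc_n$-measurable. Choose $\Dc_n$-measurable unit vectors
$$
v_i\in\xi_i(x^+),\qquad w_i\in\xi_i(\widehat y^+),\qquad\widehat f_i\in\xi_i^*(\widehat y^-).
$$
Let $f_i\in\xi_i^*(x^-)$ be the unit vector with $|f_i-\widehat f_i|=O(e^{-cn})$, and write $f=(f_i)_i$. The pairings of $f_i$ and $\widehat f_i$ with $v_i$ and $w_i$ are all at least $c_0/2$ in absolute value. For $e=(e_i)_i\in\prod_iV_i^*$, put
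$$
q_i(e):=\frac{e_i(w_i)}{e_i(v_i)}\cdot\frac{\widehat f_i(v_i)}{\widehat f_i(w_i)},\qquad p_n:=\beta(\widehat y)-\beta(x)-\sum_i\varphi_i\log\left|\frac{\widehat f_i(w_i)}{\widehat f_i(v_i)}\right|.
$$
The number $p_n$ and the coefficients of $q_i$ are $\Dc_n$-measurable. We have $q_i(f)=1+O(e^{-cn})$. In Lemma \ref{lem:subaction}, replacing $y$ by $\widehat y$ changes both sides by $O(e^{-cKn})$, so
\begin{equation}\label{eqn:analytic}
\sum_i\varphi_i\log q_i(f)=p_n+O(e^{-cKn}).
\end{equation}

Let $\log_K$ denote the Taylor polynomial of degree $K$ of $\log$ at $1$. The function
$$
e\longmapsto\Big(\sum_i\varphi_i\log_K\big(q_i(e)\big)-p_n\Big)\prod_ie_i(v_i)^K
$$
is a polynomial, homogeneous of degree $K$ in each $e_i$. So it equals $P_n(\bigotimes_ie_i^{\otimes K})$ for a $\Dc_n$-measurable linear form $P_n$. Let $\mathbf f:=\bigotimes_if_i^{\otimes K}$, which spans the limit line of $\tau_1$ at $x^-$. By Equation \eqref{eqn:analytic} and Taylor's theorem, the first factor in the display is $O(e^{-cKn})$ at $e=f$. Hence
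\begin{equation}\label{eqn:small}
|P_n(\mathbf f)|=O(e^{-cKn}).
\end{equation}
On the other hand, the derivative of $q_i$ at $s=0$ along the curve $e_i=f_i\circ\exp(sX_i)$ is
$$
q_i(f)\left(\frac{f_i(X_iw_i)}{f_i(w_i)}-\frac{f_i(X_iv_i)}{f_i(v_i)}\right).
$$
As $n\to+\infty$, we have $q_i(f)\to1$ and $[w_i]\to\xi_i(y^+)$. It follows that
\begin{equation}\label{eqn:large}
|P_n(\mathbf X\mathbf f)|\ge c_0^{rK}\big|\dot\Theta(x^-,y^+)-\dot\Theta(x^-,x^+)\big|-o(1).
\end{equation}

We now move to time $-t_n$. Put $g:=g_{-t_n}(x)$, and set
$$
Q_n:=P_n\circ\tau_1(g),\qquad\mathbf f':=\tau_1(g)^{-1}\mathbf f,\qquad\mathbf f'':=\tau_1(g)^{-1}\mathbf X\mathbf f.
$$
The form $Q_n$ is $\Dc_n$-measurable, and $\mathbf f'$ spans the limit line of $\tau_1$ at $z_n^-$. If $x\in A$, then $\mathbf f$ lies in $W_1(x)=U_1$, hence so does $\mathbf X\mathbf f$, and therefore $\mathbf f''\in W_1(z_n)$.

The operator $\tau_1(g)^{-1}\mathbf X\tau_1(g)$ sends $\mathbf f'$ to $\mathbf f''$. It is the derivation induced by the endomorphisms $\rho_i(g)^{-1}X_i\rho_i(g)$, so its norm is at most $Ke^{C_0n}\sum_i\norm{X_i}$. Note that the exponent does not depend on $K$. If $x\in A$ and $P_n(\mathbf X\mathbf f)\neq0$, we obtain
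$$
\frac{|Q_n(\mathbf f')|/|\mathbf f'|}{\norm{Q_n|_{W_1(z_n)}}}\le\frac{|\mathbf f''|}{|\mathbf f'|}\cdot\frac{|Q_n(\mathbf f')|}{|Q_n(\mathbf f'')|}=O(e^{C_0n})\cdot\frac{|P_n(\mathbf f)|}{|P_n(\mathbf X\mathbf f)|}.
$$
By \eqref{eqn:K}, \eqref{eqn:small} and \eqref{eqn:large}, this tends to $0$ almost surely on the event that $x\in A$ and $\dot\Theta(x^-,y^+)\ne\dot\Theta(x^-,x^+)$. By Lemma \ref{lem:key}, that event has probability at most $\omega(2\epsilon)$ for every $\epsilon>0$. So it is null, by Equation \eqref{eqn:omega}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:extremal}]
By Lemma \ref{lem:derivative}, for almost every $x\in A$ the function $\dot\Theta(x^-,\cdot)$ equals a constant $p$ almost everywhere for $\mu_x^+$. The law of $x^-$ has no atoms, so we can fix such an $x$ with $x^-\ne\gamma^\pm$. Choose non-zero $f_i\in\xi_i^*(x^-)$. The expression
$$
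\sum_i\varphi_if_i(X_iv_i)\prod_{j\ne i}f_j(v_j)-p\prod_jf_j(v_j)
$$
is multilinear in $(v_1,\dots,v_r)$, so it defines a linear form on $\bigotimes_iV_i$. This form vanishes on the line $\bigotimes_i\xi_i(b)$ for $\mu_x^+$-almost every $b$, and hence on $W_2(x)=U_2$.

The set of $b\in\partial G$ with $\bigotimes_i\xi_i(b)\subset U_2$ is closed and $\gamma$-invariant. It is infinite, since it carries the non-atomic measure $\mu_x^+$. So it contains $\gamma^+$ and $\gamma^-$, and $\dot\Theta(x^-,\gamma^\pm)=p$. By Equation \eqref{eqn:periods},
$$
\varphi(\lambda(\gamma))=p=-\varphi(\lambda(\gamma^{-1})).
$$
Since $\varphi$ is supporting, $\varphi(\lambda(\gamma))$ and $\varphi(\lambda(\gamma^{-1}))$ are both non-negative, so both are zero. Elements of finite order have $\lambda=0$. Thus $H$ is $\varphi$-null.
\end{proof}

\section{Extremal entropy and growth indicator}

We deduce the results of the introduction from the following statement. It needs no Zariski density. It also applies to a subgroup which is Anosov for any set of simple roots, with $\kappa$ and $\lambda$ replaced by the corresponding partial projections.

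\begin{theorem}\label{thm:general}
Let $\rho_1,\dots,\rho_r$ be projective Anosov representations of $G$, and let $\varphi$ be a supporting form. Suppose that $\varphi(u)=0$ and $\psi_G(u)>0$. Then there are $1\le m\le r$, non-elementary $\varphi$-null subgroups $H_1,\dots,H_m$, and vectors $u^{(j)}\in F_\varphi$ such that
$$
u-\sum_{j=1}^mu^{(j)}\in F_\varphi\quad\text{and}\quad\psi_G(u)\le\sum_{j=1}^m\psi_{H_j}\big(u^{(j)}\big).
$$
\end{theorem}

\begin{proof}
Let $s$ and $\mu$ be given by Lemma \ref{lem:variational}(1). Each ergodic component $\mu'$ of $\mu$ has $\lambda(\mu')\in\Bc$. Since $\varphi(\lambda(\mu))=0$, almost every component has $\lambda(\mu')\in F_\varphi$. The pair $(\lambda(\mu),h(\mu))$ is the average of the pairs $(\lambda(\mu'),h(\mu'))$, which lie in the $r$-dimensional space $\ker\varphi\times\Rb$.

In finite dimensions, the barycenter of a probability measure lies in the convex hull of any set of full measure. By Carath\'eodory's theorem for cones, there are at most $r$ ergodic measures $\mu_j$, with $\lambda(\mu_j)\in F_\varphi$, and numbers $s_j>0$, such that
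$$
u=\sum_js_j\lambda(\mu_j)\quad\text{and}\quad\psi_G(u)\le s\,h(\mu)=\sum_js_jh(\mu_j).
$$
For each $j$ with $h(\mu_j)>0$, put $u^{(j)}:=s_j\lambda(\mu_j)$ and let $H_j$ be given by Theorem \ref{thm:extremal}. The remaining terms of the first sum add up to a vector in $F_\varphi$.
\end{proof}

In products of real hyperbolic spaces, null subgroups are constrained as follows.

\begin{lemma}\label{lem:goursat}
Let $\rho_i:G\to\PO(d_i,1)$, $1\le i\le r$, be convex cocompact, and let $H\subset G$ be non-elementary. If $\lambda(H)$ lies in a linear hyperplane of $\Rb^r$, then $\ell_{\rho_i}=\ell_{\rho_j}$ on $H$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Restrict $\rho_i|_H$ to its smallest invariant totally geodesic subspace $\Hb^{p_i}$, where $p_i\ge2$. This does not change translation lengths. The restricted group has no fixed point at infinity and no proper invariant totally geodesic subspace. So its Zariski closure has Lie algebra $\mathfrak{so}(p_i,1)$ \cite[Section 4.4]{CG}.

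Let $\mathfrak l\subset\bigoplus_i\mathfrak{so}(p_i,1)$ be the Lie algebra of the Zariski closure of the image of $H$ in the product. It surjects onto each simple factor. It is not the whole sum, for otherwise Benoist's theorem would show that $\lambda(H)$ spans $\Rb^r$. By Goursat's lemma, the projection of $\mathfrak l$ to some pair of factors $i\ne j$ is the graph of an isomorphism. This graph is invariant under $H$, so the isomorphism conjugates $\Ad\rho_i|_H$ to $\Ad\rho_j|_H$. The translation length of an isometry is the logarithm of the spectral radius of its adjoint action, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Take $(\rho_1,\rho_2)=(\rho,\sigma)$, $\varphi(u):=Lu_1-u_2$ and $u:=(1,L)$. Then $\varphi$ is supporting and $F_\varphi\subset\Rb_{\ge0}\,u$. The subgroups in Equation \eqref{eqn:pair} are exactly the $\varphi$-null ones. Write $\Ec:=\Ec_{\rho\sigma}(L)$, and note that $\Ec\ge0$ by the definition of $L$.

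Let $H$ be $\varphi$-null. If $H$ is elementary, then $\delta_\rho(H)=0\le\Ec$. Otherwise, the non-trivial classes $[\widetilde g]$ of Lemma \ref{lem:jordan}(2) have length ratio exactly $L$, and counting them gives $\delta_\rho(H)\le\Ec$. This proves Equation \eqref{eqn:pair} if $\Ec=0$.

Suppose that $\Ec>0$. Use the norm $\max\{|u_1|,|u_2|/L\}$ in Equation \eqref{eqn:GI}. Choosing representatives as in Lemma \ref{lem:jordan}(1) shows that $\Ec\le\psi_G(u)$. In Theorem \ref{thm:general}, we have $u^{(j)}=s_ju$ with $s_j\ge0$ and $\sum_js_j\le1$. Since $\psi_{H_j}(u)\le\delta_\rho(H_j)$,
$$
\Ec\le\psi_G(u)\le\sum_js_j\delta_\rho(H_j)\le\max_j\delta_\rho(H_j)\le\Ec.
$$
This proves Equation \eqref{eqn:pair}. So far we have used only that $\rho$ and $\sigma$ are projective Anosov, with $\delta_\rho$ defined by means of $\kappa_\rho$.

Finally, if $\Ec>0$, then there is a non-elementary subgroup on which $\ell_\sigma=L\,\ell_\rho$. By Lemma \ref{lem:goursat}, we also have $\ell_\sigma=\ell_\rho$ on it. Hence $L=1$.
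\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GI}]
By Quint's theorem, $\psi_\Ga$ is superadditive and non-negative on $\Bc_\Ga$. So every choice allowed in the maximum satisfies
$$
\psi_\Ga(u)\ge\sum_j\psi_\Ga\big(u^{(j)}\big)\ge\sum_j\psi_{H_j}\big(u^{(j)}\big).
$$
If $\psi_\Ga(u)=0$, then equality holds with $m=0$. Otherwise, it holds for the choice given by Theorem \ref{thm:general}. In particular, $\psi_\Ga=0$ on $F_\varphi$ if all $\varphi$-null subgroups are elementary.

Conversely, let $H$ be non-elementary and $\varphi$-null. By Lemma \ref{lem:jordan}(2), $\varphi\circ\kappa$ is bounded on $H$, so $\psi_H=-\infty$ outside $\ker\varphi$. Since $H$ contains a non-abelian free group, the number of $g\in H$ with $\norm{\kappa(g)}\le T$ grows exponentially. By compactness of the unit sphere, $\psi_H(u)>0$ for some $u$. Then $\psi_\Ga(u)>0$ and $u\in F_\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vanishing}]
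By Theorem \ref{thm:GI}, it suffices in each case to rule out a non-elementary $\varphi$-null subgroup $H$. Such a subgroup contains an element $g$ of infinite order, and $\lambda(g)\ne0$.

(1) The opposition involution $\iota$ is a reflection of the plane $\mathfrak a$, and $\lambda(g^{-1})=\iota(\lambda(g))$. It preserves $\Bc_\Ga$, which has non-empty interior, so it exchanges the two boundary rays. Hence $\lambda(g)$ and $\lambda(g^{-1})$ cannot lie in the same face.

(2) By Benoist's theorem, $H$ is not Zariski dense.

(3) By Lemma \ref{lem:goursat}, the non-zero vector $\lambda(g)\in F_\varphi$ has two equal coordinates.
\end{proof}

\section{Positive extremal entropy for a closed surface}

\begin{proof}[Proof of Proposition \ref{prop:three}]
By Kerckhoff's convexity theorem \cite{Kerckhoff}, the function $t\mapsto\ell_{\rho_t}(g)$ is strictly convex if the closed geodesic in the class of $g$ crosses $c$. Otherwise it is constant. The three representations are distinct points of Teichm\"uller space, so their length functions are pairwise distinct. The Goursat argument in the proof of Lemma \ref{lem:goursat} then shows that $\Ga$ is Zariski dense.

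By convexity, $\varphi(u):=u_1-2u_2+u_3$ is a supporting form. Moreover, $\varphi(\lambda(g))=0$ exactly when $g$ is conjugate into $H:=\pi_1(S-c)$. The three restrictions to $H$ are conjugate, so $(1,1,1)\in F_\varphi\subset\partial\Bc_\Ga$, and
$$
\psi_\Ga(1,1,1)\ge\psi_H(1,1,1)=\delta_{\rho_0}(H)>0.
$$

Conversely, let $H'$ be a non-elementary $\varphi$-null subgroup. Each of its elements fixes a vertex of the Bass--Serre tree dual to $c$. So either $H'$ fixes a vertex, or it is an increasing union of subgroups of edge stabilizers. The second case is impossible, because edge stabilizers are cyclic. Thus $H'$ is conjugate into $H$. It follows that $\psi_{H'}=-\infty$ outside the ray through $(1,1,1)$, and that $\psi_{H'}(1,1,1)\le\delta_{\rho_0}(H)$. Theorem \ref{thm:GI} now gives $\psi_\Ga(1,1,1)\le\delta_{\rho_0}(H)$.
\end{proof}

\end{document}
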